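# Partial regularity of stationary $p$-harmonic maps into arbitrary targets

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $1<p\le n$, we prove that a stationary $p$-harmonic map from a domain in $\mathbb R^n$ into any closed manifold is $C^{1,\alpha}$ outside a closed set of zero $(n-p)$-dimensional Hausdorff measure. This extends Bethuel's theorem from $p=2$ to all exponents. For $p\ne2$ it was known only for homogeneous targets.

## 1. Introduction

Let $U\subset\mathbb R^n$ be open, let $1<p\le n$, and let $\mathcal N\subset\mathbb R^d$ be a smooth closed submanifold. A weakly $p$-harmonic map $u\in W^{1,p}(U,\mathcal N)$ solves a system
$$-\operatorname{div}(|\nabla u|^{p-2}\nabla u)=h,\qquad |h|\le\Lambda|\nabla u|^p, \tag{1}$$
where $h$ is given by the second fundamental form of $\mathcal N$. The map is *stationary* if, in addition,
$$\int |\nabla u|^{p-2}\big(|\nabla u|^2\delta_{ij}-p\,\partial_iu\cdot\partial_ju\big)\partial_iX^j\,dx=0\quad\text{for all }X\in C_c^\infty(U,\mathbb R^n). \tag{2}$$

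### Previous results

- For $p=2$, partial regularity of stationary maps is due to Evans [E] for spheres and to Bethuel [B] for all targets. Rivière and Struwe [RS] gave another proof.
- For all $p$, *minimizers* are regular outside a set of dimension at most $n-\lfloor p\rfloor-1$ [HL, L].
- For $p\neq2$, partial regularity of stationary maps is known for spheres [F, S, T] and homogeneous targets [TW]. For general targets it is known under the extra hypothesis $u\in W^{2,p}$ [RSt]. Naber, Valtorta and Veronelli [NVV] note that the missing $\varepsilon$-regularity theorem is the only reason their theory is restricted to homogeneous targets.
- For $p=n\ge3$, weak solutions are continuous if $n$ is even and $u\in W^{n/2,2}$ [MPS], or more generally if $\nabla u$ lies in the Lorentz space $L^{n,2}$ [MS1]. Antisymmetry of the potential alone does not give continuity [MS2, Sch].

### New results

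**Theorem A.** *Let $1<p\le n$ and let $u\in W^{1,p}(U,\mathcal N)$ be a stationary $p$-harmonic map, with $\mathcal N$ arbitrary. Then $u\in C^{1,\alpha}_{\rm loc}(U\setminus\Sigma)$, where $\Sigma$ is relatively closed and $\mathcal H^{n-p}(\Sigma)=0$. In particular, $\Sigma=\emptyset$ if $p=n$.*

*If $p$ is not an integer, then $\dim\Sigma\le n-\lfloor p\rfloor-1$, and sequences of such maps with bounded energy are strongly precompact in $W^{1,p}_{\rm loc}$.*

This follows from an $\varepsilon$-regularity theorem that requires no structure of $h$.

**Theorem B.** *There are $\varepsilon_0,\alpha,C>0$, depending only on $n,d,p,\Lambda$, with the following property. If $u\in W^{1,p}(B_1,\mathbb R^d)$ satisfies (1), (2) and $\int_{B_1}|\nabla u|^p\le\varepsilon_0$, then $\|\nabla u\|_{C^{0,\alpha}(B_{1/2})}\le C$.*

For $p\le2$, a Morrey bound can replace stationarity. This is new for $p<2$.

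**Theorem C.** *Let $1<p\le2\le n$. There is $\varepsilon=\varepsilon(n,p,\mathcal N)>0$ such that every weakly $p$-harmonic map $u:U\to\mathcal N$ satisfying $r^{p-n}\int_{B_r(x)}|\nabla u|^p\le\varepsilon^2$ for all $B_r(x)\subset U$ is locally Hölder continuous.*

We make no claim about non-stationary $n$-harmonic maps for $n\ge3$.

### Method

We start from the idea of Miśkiewicz, Petraszczuk and Strzelecki [MPS]: estimate the gradient *below* the natural exponent, and gain a small factor of *mean oscillation* in the critical term. Section 2 carries their gauge and commutator argument to Morrey spaces and proves Theorem C.

For $p>2$ that argument falls short by $p-2$ powers of the mean oscillation. In [MPS] these are supplied by extra derivatives. Sections 3–6 use stationarity instead, and are logically independent of Section 2. Monotonicity makes the mean oscillations summable over all scales, except on balls where the energy concentrates near an $(n-p)$-plane. Such balls exist only for integer $p$. On them, the concentrated energy is negligible below the natural exponent and has a favourable sign in (2).

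**Notation.** We write $p'=p/(p-1)$ and $k=n-p$. We fix a radial mollifier $\varphi_r\geq 0$ supported in $B_r$, and a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Constants depend only on $n,d,p,\Lambda$, and in Section 2 on $\mathcal N$.

## 2. The commutator argument: proof of Theorem C

Let $q=p-\varepsilon\ge(p+1)/2$, and put
$$[f]_{q,O}=\sup_{B_r(x)\subset O}\Big(r^{q-n}\int_{B_r(x)}|f|^q\Big)^{1/q}.$$
On the torus $\mathbb T=(\mathbb R/20\mathbb Z)^n$ we write $[f]_q$, using radii at most $10$. Poincaré's inequality gives $\|b\|_{\rm BMO}\le C[\nabla b]_q$.

Let $H=\mathrm{Id}-\nabla\Delta^{-1}\operatorname{div}$. We use two known estimates, whose constants are uniform for small $\varepsilon$:
$$\|H(bf)-bHf\|_X\le C\|b\|_{\rm BMO}\|f\|_X, \tag{3}$$
$$\|H(|Y|^{-\varepsilon}Y)\|_{q/(1-\varepsilon)}\le C\big(\|HY\|_q^{1-\varepsilon}+\varepsilon\|Y\|_q^{1-\varepsilon}\big). \tag{4}$$
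In (3), the norm is that of $L^s$, $1<s<\infty$ [CRW], or $[\,\cdot\,]_q$ [DR]. Estimate (4) is the Iwaniec–Sbordone stability theorem [IS].

Following Rivière [R], write the equation as
$$-\operatorname{div}(|\nabla u|^{p-2}\nabla u)=|\nabla u|^{p-2}\Omega_u\cdot\nabla u,\qquad \Omega_v=\sum_l b_l(v)\nabla v^l,$$
with fixed $b_l\in C_c^\infty(\mathbb R^d,\mathfrak{so}(d))$.

**Lemma 1.** *If $v\in W^{1,p}(\mathbb T,\mathbb R^d)$ and $[\nabla v]_q\le a$ with $a$ small, there is $Q\in W^{1,p}(\mathbb T,SO(d))$ such that $\widetilde\Omega=Q^\top\nabla Q+Q^\top\Omega_vQ$ satisfies*
$$[\nabla Q]_q\le Ca,\qquad \|\widetilde\Omega\|_p\le Ca\|\nabla v\|_p.$$

*Proof.* By mollification and weak compactness, we may assume that $v$ is smooth. We apply Uhlenbeck's continuity method to $t\Omega_v$, $0\le t\le1$. We seek $Q\in W^{1,2n}$ with $\operatorname{div}\widetilde\Omega=0$ and $[\nabla Q]_q\le\eta$, where $\eta$ is a small constant. At $t=0$, take $Q=\mathrm{Id}$.

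For any such $Q$ we have $\widetilde\Omega=H\widetilde\Omega$. Each term of $\widetilde\Omega$ is a gradient times a coefficient of BMO norm at most $C([\nabla Q]_q+a)$. Since $H$ annihilates gradients, (3) gives
$$\|\widetilde\Omega\|_X\le C([\nabla Q]_q+a)(\|\nabla Q\|_X+\|\nabla v\|_X)$$
in $L^p$, $L^{2n}$ and the Morrey norm. Also $|\nabla Q|\le|\widetilde\Omega|+C|\nabla v|$. Absorption yields $\|\nabla Q\|_X\le C\|\nabla v\|_X$. This proves the stated bounds, the improvement $[\nabla Q]_q\le\eta/2$, and closedness in $t$.

For openness, replace $Q$ by $Qe^\xi$. The linearized operator $\xi\mapsto\Delta\xi+\operatorname{div}[\widetilde\Omega,\xi]$ is Fredholm of index zero between the mean-zero, $\mathfrak{so}(d)$-valued spaces $W^{1,2n}$ and $W^{-1,2n}$. On its kernel, $\nabla\xi=(H-\mathrm{Id})[\widetilde\Omega,\xi]$, so (3) gives $[\nabla\xi]_q\le Ca[\nabla\xi]_q$. The kernel is therefore trivial, and the implicit function theorem applies. ∎

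*Proof of Theorem C.* We claim that, for suitable $\rho,\varepsilon$, every map on $B_4$ satisfying the hypothesis obeys
$$\Big(\rho^{q-n}\int_{B_\rho}|\nabla u|^q\Big)^{1/q}\le\tfrac12[\nabla u]_{q,B_4}. \tag{5}$$
Rescaling then gives $[\nabla u]_{q,B_r(x)}\le\frac12[\nabla u]_{q,B_{4r/\rho}(x)}$. Iteration and Morrey's Dirichlet growth theorem finish the proof.

To prove (5), consider maps $u_i$ with $\varepsilon_i\to0$, $q_i=p-\varepsilon_i$ and $a_i=[\nabla u_i]_{q_i,B_4}>0$. Then $a_i\to0$. Let $\bar u_i$ be the mean on $B_3$. Put $v_i=\bar u_i+\eta_0(u_i-\bar u_i)$, where $\eta_0\in C_c^\infty(B_3)$ equals $1$ on $B_2$. The Poincaré and John–Nirenberg inequalities give $[\nabla v_i]_{q_i}\le Ca_i$ and $\|\nabla v_i\|_p^p\le C\varepsilon_i^2$.

Take $Q_i$ from Lemma 1 and set $\Xi_i=Q_i^\top\nabla v_i/a_i$. Then $[\Xi_i]_{q_i}\le C$, and $\|H\Xi_i\|_{q_i}\le Ca_i$ by (3). On $B_2$,
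$$-\operatorname{div}(|\Xi_i|^{p-2}\Xi_i)=|\Xi_i|^{p-2}\widetilde\Omega_i\cdot\Xi_i. \tag{6}$$
The right side has $L^1$ norm at most $Ca_i^{2-p}\varepsilon_i^2\le C\varepsilon_i^2$. Here we need $p\le2$.

A subsequence of $\Xi_i$ converges weakly in every $L^t$, $1<t<p$, to a gradient $\nabla w$ with $[\nabla w]_p\le C$. Put $Y_i=\Xi_i-\nabla w$ and $s_i=q_i/(1-\varepsilon_i)$. Write
$$G_i:=|Y_i|^{-\varepsilon_i}Y_i=\nabla\phi_i+HG_i,\qquad \int\phi_i=0.$$
By (4), $\|HG_i\|_{s_i}\to0$. The $G_i$ are bounded in $L^p$ and $G_i-Y_i\to0$ in $L^1$, so $G_i\rightharpoonup0$ in $L^p$. Rellich's theorem gives $\|\phi_i\|_{s_i}\to0$. The kernel of $\Delta^{-1}\operatorname{div}$ is $O(|x|^{1-n})$, so the Morrey bound gives
$$\|\phi_i\|_\infty\le C\sum_{j\ge0}2^{-j\varepsilon_i}\le C/\varepsilon_i.$$

Test (6) with $\chi(|x|)\phi_i$, noting that $s_i'=q_i/(p-1)$. The preceding facts imply
$$\int\chi(|x|)\big(|\Xi_i|^{p-2}\Xi_i-|\nabla w|^{p-2}\nabla w\big):G_i\to0.$$
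Hence $\int_{B_1}(|\Xi_i|+|\nabla w|)^{p-2}|Y_i|^{2-\varepsilon_i}\to0$, and Hölder's inequality gives $\|Y_i\|_{L^{q_i}(B_1)}\to0$.

Thus $w$ solves the $p$-Laplace system in $B_1$, and $|\nabla w|\le C$ on $B_{1/2}$ by (23) below. For $\rho\le1/2$, the left side of (5) divided by $a_i$ has upper limit at most $C\rho$, with $C$ independent of the sequence. Choosing $C\rho<1/2$ proves (5) by contradiction. ∎

## 3. Monotonicity and flat balls

From now on, $u$ satisfies (1) and (2). Define
$$d\mu=|\nabla u|^pdx,\qquad S_{ij}=p\frac{\partial_iu\cdot\partial_ju}{|\nabla u|^2},\qquad A=\mathrm{Id}-S.$$
Then $S\ge0$, $\operatorname{tr}S=p$ and $\operatorname{tr}A=k$, $\mu$-almost everywhere. Identity (2) says that $\int A:\nabla X\,d\mu=0$. It extends to compactly supported Lipschitz fields.

With $\xi=x'-x$, put
$$\Theta(x,r)=r^{-k}\!\int\Big(1-\frac{|\xi|^2}{r^2}\Big)_+d\mu(x'),\qquad D(x,r)=r^{-k-2}\!\int_{B_r(x)}S_{x'}(\xi,\xi)\,d\mu(x').$$
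Testing with $(1-|\xi|^2/r^2)_+\xi$ gives $r\partial_r\Theta=2D$. So $\Theta$ is nondecreasing in $r$, and
$$D(x,r)\le C\big(\Theta(x,2r)-\Theta(x,r)\big). \tag{7}$$

For a ball $B$ of radius $r$ with $1200B\Subset U$, and for $0<\rho\le1$, define
$$m(B)=r^{-k}\mu(2B),\qquad P_\rho(B)=\int_{100B}\Big(1-\frac{\Theta(x,\rho r)}{\Theta(x,1000r)}\Big)d\mu(x).$$
The mean oscillation of $u$ on $B$ is at most $Cm(B)^{1/p}$. The quantity $P_\rho$ is nonincreasing in $\rho$.

**Lemma 2.** *For $j\ge0$, let $\mathcal B_j$ consist of balls of radius $r_j=2^{-j}r_0$ with $r_j/2$-separated centres. Suppose all the balls $100B$ lie in a set $O$ on which $\Theta(\cdot,1000r_0)\le E$. Then, for $\gamma>0$,*
$$\sum_j\sum_{B\in\mathcal B_j}m(B)^\gamma P_\rho(B)\le C_\gamma\log(2/\rho)\,E^\gamma\mu(O).$$

*Proof.* We have $m(B)\le C\Theta(x,1000r_j)$ on $100B$, and these balls have bounded overlap for each $j$. Also $a^\gamma(1-b/a)\le C_\gamma(a^\gamma-b^\gamma)$ for $0\le b\le a$. The sum is therefore at most
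$$C_\gamma\int_O\sum_j\big(\Theta(x,1000r_j)^\gamma-\Theta(x,\rho r_j)^\gamma\big)d\mu.$$
The intervals $[\rho r_j,1000r_j]$ overlap at most $C\log(2/\rho)$ times, so monotonicity gives the result. ∎

The next lemma uses the covariance argument of Naber and Valtorta [NV1]. Its integrality conclusion is a quantitative relative of Marstrand's theorem; compare [CPT].

**Lemma 3.** *There is $c_0>0$ such that $P_1(B)<c_0\mu(B)$ implies that $p$ is an integer. In that case, rescale $B$ to radius $1$ and write $m=m(B)$, $P_1=P_1(B)$. Then $\Theta(\cdot,400)\le Cm$ on $100B$, and*
$$\int_{100B}D(x,\rho)\,d\mu\le Cm\,P_{\min(\rho,1)}(B)\qquad(0<\rho\le200). \tag{8}$$
*There are orthonormal coordinates $x=(y,z)\in\mathbb R^k\times\mathbb R^p$, with origin in $2B$ and with $y=0$ at the centre of $B$, for which the following hold. Let $\pi,\pi^\perp$ be the coordinate projections and $\tau=S:\pi=A:\pi^\perp\ge0$. Then*
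$$\int_{100B}|z|^2d\mu+\int_{50B}\tau\,d\mu\le CP_1. \tag{9}$$
*Every positive semidefinite Lipschitz matrix field $M$ supported in $50B$ satisfies*
$$\int A:M\,d\mu\ge-C(\|M\|_\infty+\operatorname{Lip}M)(mP_1)^{1/2}. \tag{10}$$

*Proof.* If $c_0<1/2$, some $x\in B$ has $\Theta(x,1000)\le2\Theta(x,1)\le2m$. Hence $\mu(500B)\le Cm$. This bounds $\Theta(\cdot,400)$, and (8) follows from (7) and monotonicity.

Let $\bar x$ be the barycentre of $\mu$ on $100B$, and let
$$\Gamma=\int_{100B}(x-\bar x)\otimes(x-\bar x)\,d\mu.$$
Choose a cutoff $\eta$ supported in $100B$ and equal to $1$ on $2B$. Let $\bar A$ be the mean of $A$ with respect to $\eta\mu$. For $\mu$-almost every $x'$,
$$S_{x'}:\Gamma\le\int_{100B}S_{x'}(x'-x,x'-x)\,d\mu(x).$$
Integrating against $\eta\mu$ and using (8) with $\rho=200$ gives $(\mathrm{Id}-\bar A):\Gamma\le CP_1$.

Let $e_i$ be an orthonormal eigenbasis of $\bar A$, with eigenvalues $\nu_i\le1$. Testing (2) with $\eta\,((x-\bar x)\cdot e_i)e_i$ gives $\nu_i^2\le C\Gamma(e_i,e_i)/m$. Consequently
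$$\nu_i^2(1-\nu_i)\le CP_1/m\le Cc_0.$$
Every $\nu_i$ is thus close to $0$ or $1$, and their sum is $k$. For small $c_0$, this forces $k$ to be an integer, with exactly $p$ eigenvalues close to $0$.

Take their eigenvectors as the $z$-directions, with $z(\bar x)=0$. Then $\int_{100B}|z|^2d\mu\le CP_1\le Cc_0\mu(B)$. In particular, the plane $\{z=0\}$ meets $2B$, and the origin can be chosen as stated.

Next test with $\eta_1^2z$, where $\eta_1$ is radial, equals $1$ on $B_{60}$ and is supported in $B_{90}$. Since
$$|A(z,\nabla\eta_1)|\le C(|z|^2+|z|\tau^{1/2}),$$
absorption proves (9).

Finally, let $e_a$ be a $z$-direction and $e_j$ any coordinate direction. Testing with $fz_ae_j$ gives
$$\Big|\int fA_{aj}\,d\mu\Big|\le C\operatorname{Lip}(f)(mP_1)^{1/2}$$
for $f$ supported in $50B$. The remaining block of $A-\pi$ is bounded by $C\tau$. Since $\pi:M\ge0$, this proves (10). ∎

## 4. The flux through a flat ball

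In this section $p\ge2$ is an integer and $\sigma=1/(2p-2)$.

**Proposition 4.** *There are $m_0,\gamma_0>0$ with the following property. Let $B$ have radius $1$, and suppose that*
$$0<m:=m(B)\le m_0,\qquad P:=P_m(B)<m^\sigma\mu(B).$$
*Use the coordinates of Lemma 3. There is $0<\theta\le m^{\gamma_0}$ such that*
$$\mu\big(50B\cap\{|z|\ge\theta^3\}\big)\le CP, \tag{11}$$
*and every $1$-Lipschitz $f:\mathbb R^k\to\mathbb R^d$ with $|f|\le1$ and support in $\{|y|\le1\}$ satisfies*
$$\Big|\int h\cdot f(y)\chi(|z|/\theta)\,dx\Big|^{p'}\le Cm^{\gamma_0}P. \tag{12}$$

The proof uses harmonic approximation in the manner of Allard [A], a radial field centred on a curved graph as in [NV2], and the Sacks–Uhlenbeck comparison with spherical means [SU].

*Proof.* Let $C_0$ be a constant for which $\int_{\mathbb S^{p-1}}|v-\bar v|^p\le C_0\int_{\mathbb S^{p-1}}|\nabla v|^p$ holds for $\mathbb R^d$-valued maps. Fix
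$$\beta=\frac1{2p^2(1+C_0)}.$$
Put $\delta=P/m\le m^\sigma$. Define small parameters by
$$m=\kappa^N,\qquad\kappa=\lambda^N,\qquad\lambda=\theta^N,\qquad\theta=\ell^N.$$
Fix $N$ so large that each of
$$\ell^{-n-1}\theta^\beta,\quad\theta^{2/p},\quad\lambda\theta^{-2},\quad\lambda^{-n}\kappa^{1/(2p)},\quad(\ell\kappa)^{-1}m^{1/p},\quad\theta^{-3n-6}\delta^{1/2}$$
is at most $\ell$. We use these bounds without further comment. Set $\gamma_0=N^{-4}$, so that $\ell=m^{\gamma_0}$, and take $m_0$ small.

If $x\in50B$ and $|z|\ge\theta^3$, then (9) gives
$$\Theta(x,m)\le\Theta(x,\theta^3/2)\le C\theta^{-3k-6}P\le C\ell m.$$
On the other hand, $\Theta(x,1000)\ge cm$. The integrand defining $P$ is therefore at least $1/2$ at $x$. This proves (11).

**Step 1: an approximating graph.** Let $\mathcal C=\{|y|\le2,\ |z|\le1\}$. We construct $w(y)\in\mathbb R^p$ with $\|w\|_{C^2}\le C\delta^{1/2}$ such that, on $\mathcal C$,
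$$|z-w(y)|\le C\ell\big(D(x,\ell)/m\big)^{1/2}+C\ell^{-k-1}(|z|^2+\delta). \tag{13}$$
If $k=0$, take $w=0$; the estimate will not be needed.

Put $K_s(x)=s^{-k}\chi(2|x|/s)$ and $\chi_0(z)=\chi(|z|/5)$. For $|y|\le2$, define
$$\big(a_s(y),b_s(y)\big)=\int K_s(y-y',0)\,\chi_0(z')\,(1,z')\,d\mu(x'),\qquad w=b_{10}/a_{10}.$$
We have $a_{10}\ge cm$, $\|a_{10}\|_{C^2}\le Cm$ and $\|b_{10}\|_{C^2}\le C(mP)^{1/2}$. These give the bound on $w$.

The function $K_\ell(\cdot,0)-K_{10}(\cdot,0)$ is radial on $\mathbb R^k$ and has integral zero. It therefore equals $\Delta\Phi$, with $\Phi$ supported in $\{|y|\le10\}$ and $\|\Phi\|_{C^2}\le C\ell^{-k}$. For translates of $\Phi$, test (2) with
$$\chi_0\nabla\Phi\qquad\text{and}\qquad\chi_0(z_a\nabla\Phi-\Phi e_a).$$
The symmetric gradient of $z_a\nabla\Phi-\Phi e_a$ is $z_a\nabla^2\Phi$. Moreover, $|S:\nabla^2\Phi|\le C\ell^{-k}\tau$ and $|\nabla\chi_0|\le C|z|^2$. So (9) yields
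$$|a_\ell-a_{10}|+|b_\ell-b_{10}|\le C\ell^{-k}P.$$

The field $K_\ell(\xi)\xi$ is the gradient of a compactly supported function. Hence (2) gives $\int K_\ell(\xi)A\xi\,d\mu(x')=0$. By Cauchy–Schwarz,
$$\Big|\int K_\ell(\xi)\xi\,d\mu(x')\Big|=\Big|\int K_\ell(\xi)S\xi\,d\mu(x')\Big|\le C\ell\big(mD(x,\ell)\big)^{1/2}.$$
In the $z$-component of the first integral, insert $\chi_0(z')$, which equals $1$ on the support. Then replace the kernel by $K_\ell(y-y',0)$. The error is at most $C\ell^{-k-1}(m|z|^2+P)$, and the resulting integral is
$$b_\ell-a_\ell z=a_{10}(w-z)+O(\ell^{-k}P).$$
This proves (13).

**Step 2: an upper bound for the angular stress.** Define
$$\omega(t)=\frac{\chi(2t)\,(1-\chi(t/\theta^2))}{(t/\theta)^\beta+(\theta/t)^\beta},\qquad\psi(t)=\int_t^\infty\omega(s)\frac{ds}s.$$
The function $\omega$ is supported in $[\theta^2,1]$, and $\omega\ge c$ on $[\theta,2\theta]$. Also
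$$|t\omega'|\le\beta\omega+C\theta^\beta\mathbf 1_{[\theta^2,2\theta^2]\cup[1/2,1]}.$$
Integration gives $\omega\le\psi+C\theta^\beta$. Directly from the definition, $\psi\le C$ and $t\psi+t\omega\le C\theta^\beta$.

We evaluate $\omega$ and $\psi$ at $|z|$. For $k\ge1$, (8), (9) and (13) imply
$$\int_{\mathcal C}\psi^2|z-w|^2d\mu\le C\ell^2P+C\ell^{-2k-2}(\theta^{2\beta}+\delta)P\le C\ell^2P. \tag{14}$$

Let $\Pi(y)$ be the orthogonal projection onto the normal space of the graph of $w$. Put
$$Z=\Pi(y)(0,z-w(y)),\qquad\phi=\chi(|y|),\qquad e=(0,z/|z|).$$
Since $\Pi$ annihilates tangent vectors, $\nabla Z=\Pi+O(\delta^{1/2}|z-w|)$. Also
$$|A(Z,\nabla\phi)|\le C|z-w|(\delta^{1/2}+\tau^{1/2}).$$
Test (2) with $\phi\psi Z$. Cauchy–Schwarz, (9) and (14) give
$$\int\phi\Big(\psi\,A:\Pi-\omega\,\frac{A(Z,e)}{|z|}\Big)d\mu\le C\ell P.$$
If $k=0$, the left side is exactly zero.

Because $\Pi$ has rank $p=\operatorname{tr}S$, we have $A:\Pi\ge0$. We may therefore discard the region $|z|<\theta^2$. On the rest, replace $\Pi$ by $\pi^\perp$ and $Z$ by $(0,z)$. By (11), this costs at most $C\theta^{-2}\delta^{1/2}P$. Finally use $\psi\tau\ge\omega\tau-C\theta^\beta\tau$. With
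$$W=\phi\omega,\qquad\pi^\circ=\pi^\perp-e\otimes e,$$
we obtain
$$\int W\,A:\pi^\circ\,d\mu\le C\ell P. \tag{15}$$

**Step 3: removing concentrated energy.** Let $V=\{|y|\le3,\ \theta^2/2\le|z|\le2\}$, and let $V^+$ be its $100\lambda$-neighbourhood. By (11), $\mu(V^+)\le CP$. Write $u_\lambda=\varphi_\lambda*u$. We construct $0\le\zeta\le1$ such that, with $g=1-\zeta$,
$$\int\zeta W\,A:\pi^\circ\,d\mu\ge-C\kappa^{1/2}P, \tag{16}$$
$$\int\zeta|\nabla u|^q\,dx\le C\kappa^{1/(2p)}P^{q/p}\qquad(1\le q\le p-1), \tag{17}$$
$$\int_Vg\,|u-u_\lambda|\,d\mu\le C\kappa^{-1}m^{1/p}P. \tag{18}$$

For each $j\ge0$, take the balls of radius $2^{-j}\lambda$ centred on a maximal $2^{-j-1}\lambda$-separated subset of $V$. Call such a ball $B'$ *flat* if $P_1(B')<\kappa\mu(B')$.

Vitali's lemma gives flat balls $B^i=B_{r_i}(x_i)$ such that the $2B^i$ are disjoint and the $10B^i$ cover all flat balls. There are finitely many of each radius, so we can order them by nonincreasing radius. Put
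$$\chi_i=\chi\Big(\frac{|x-x_i|}{10r_i}\Big),\qquad\zeta_i=\max_{l\le i}\chi_l-\max_{l<i}\chi_l,\qquad\zeta=\sum_i\zeta_i,$$
where an empty maximum is $0$. Then $\zeta=1$ on every flat ball. Each $\zeta_i$ is nonnegative, is $C/r_i$-Lipschitz, and vanishes outside $20B^i$.

Apply the rescaled (10) on $B^i$ to $M=\zeta_iW\pi^\circ$. The resulting lower bound is $-C\kappa^{1/2}\mu(2B^i)$. Summation proves (16).

Next split $20B^i$ into the $\kappa^{1/4}r_i$-neighbourhood of its plane and the remainder. The first parts have total volume at most $C\kappa^{1/2}$. By (9), the remainders have total $\mu$-measure at most $C\kappa^{1/2}P$. Hölder's inequality on the two unions proves (17).

Finally, let $x\in V$ be a Lebesgue point of $u$ with $g(x)>0$. No ball of our families containing $x$ is flat. Telescoping the mollifications and applying Poincaré's inequality gives
$$|u(x)-u_\lambda(x)|\le C\sum_{B'\ni x}m(B')^{1/p}.$$
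Thus the left side of (18) is at most $C\kappa^{-1}\sum_{B'}m(B')^{1/p}P_1(B')$. Lemma 2, with $O=V^+$ and $E=Cm$, proves (18).

Let $\nabla'u=\nabla u\,(\mathrm{Id}-\pi^\circ)$ be the non-angular part of the gradient, and put
$$I=\int Wg|\nabla u|^p\,dx,\qquad I'=\int Wg|\nabla'u|^p\,dx.$$
Since $p\ge2$,
$$|\nabla u|^pA:\pi^\circ\ge(p-1)|\nabla u|^p-p\big(|\nabla u|^p-|\nabla'u|^p\big).$$
Subtracting (16) from (15) therefore gives
$$(p-1)I\le p(I-I')+C\ell P. \tag{19}$$

**Step 4: comparison with spherical means.** Let $v$ be the mean of $u_\lambda$ over the spheres on which $y$ and $|z|$ are constant. We work on $V_0=\mathcal C\cap\{|z|\ge\theta^2\}$, which contains the support of $W$. The spheres are connected, so on $V_0$
$$|\nabla v|+\frac{|u_\lambda-v|}{|z|}\le C\sup_{V_0}|\nabla u_\lambda|\le C\lambda^{-n}P^{1/p}. \tag{20}$$

The projection $\pi^\circ$ varies by at most $C\lambda\theta^{-2}$ on each mollification ball. Hence
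$$|\nabla u_\lambda|\le\varphi_\lambda*(g|\nabla u|)+R,\qquad|\nabla'u_\lambda|\le\varphi_\lambda*(g|\nabla'u|)+R,$$
where $R=\varphi_\lambda*\big((\zeta+C\lambda\theta^{-2})|\nabla u|\big)$. By (17), $\|R\|_{L^p(V_0)}\le C\ell P^{1/p}$.

Moreover, $|\nabla v|$ is at most the spherical mean of $|\nabla'u_\lambda|$. The weight $W$ is constant on the spheres, and $|\varphi_\lambda*W-W|\le C\ell$. Jensen's inequality and the spherical Poincaré inequality now give
$$\int W|\nabla v|^p\le I'+C\ell P,\qquad\int W\frac{|u_\lambda-v|^p}{|z|^p}\le C_0I+C\ell P. \tag{21}$$

Choose a smooth radial truncation $T:\mathbb R^d\to\mathbb R^d$ with $T(a)=a$ for $|a|\le\ell$, with $|T(a)|\le\min(|a|,2\ell)$, and with $0\le\nabla T\le\mathrm{Id}$. Then
$$|\nabla u|^{p-2}\nabla u:\nabla\big(T(u-v)\big)\ge\mathbf 1_{\{|u-v|\le\ell\}}|\nabla u|^p-|\nabla u|^{p-1}|\nabla v|.$$
By (18), (20) and Chebyshev's inequality, $\int_{\{|u-v|>\ell\}}Wg\,d\mu\le C\ell P$. Also $\int|h|\,W|T(u-v)|\le C\ell P$. Testing (1) with $WT(u-v)$ therefore yields
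$$I\le\int W|\nabla u|^{p-1}|\nabla v|+\int|\nabla W||\nabla u|^{p-1}|u-v|+C\ell P.$$

On $V_0$ we have $|\nabla W|\le(\beta W+C\theta^\beta)/|z|$. We make three changes to the right side, each costing at most $C\ell P$.

1. Replace $|u-v|$ by $|u_\lambda-v|$, using $\|u-u_\lambda\|_{L^p(V_0)}\le C\lambda P^{1/p}$.
2. Remove the term containing $\theta^\beta$, using Hölder's inequality and the spherical Poincaré inequality.
3. Insert the factor $g$, using (20) and (17) with $q=p-1$.

Young's inequality and (21) then give
$$I\le\int Wg|\nabla u|^{p-1}\Big(|\nabla v|+\beta\frac{|u_\lambda-v|}{|z|}\Big)+C\ell P\le\frac I{p'}+\frac{I'}p+\beta(1+C_0)I+C\ell P.$$
By the choice of $\beta$, this says that $p(I-I')\le I/2+C\ell P$. Together with (19), it proves
$$I\le C\ell P.$$

**Step 5: the flux.** By (1), the integral in (12) has absolute value at most
$$\frac C\theta\int_{\{|y|\le1,\ \theta\le|z|\le2\theta\}}|\nabla u|^{p-1}+C\int_{\{|y|\le1,\ |z|\le2\theta\}}\tau^{1/2}|\nabla u|^{p-1}.$$
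The first region has volume at most $C\theta^p$, and $W\ge c$ there. Splitting $1=g+\zeta$ bounds the first term by
$$CI^{1/p'}+C\theta^{-1}\kappa^{1/(2p)}P^{1/p'}\le C(\ell P)^{1/p'}.$$
By Hölder's inequality and (9), the second term is at most
$$C\Big(\int_{50B}\tau\,d\mu\Big)^{\frac12}\Big(\int_{50B}|z|^2d\mu\Big)^{\frac{p-2}{2p}}\Big(\int_{|z|\le2\theta}|z|^{2-p}dz\Big)^{\frac1p}\le C\theta^{2/p}P^{1/p'}.$$
Since $\ell=m^{\gamma_0}$, this proves (12). ∎

## 5. The right-hand side is small in $W^{-1,p'}$

**Proposition 5.** *For every $1<p\le n$ there are $\varepsilon_1,\gamma>0$ such that, if $B_{2000}\subset U$ and $E:=\mu(B_{2000})\le\varepsilon_1$, then*
$$\Big|\int h\cdot f\Big|\le CE^{(1+\gamma)/p'}\|\nabla f\|_p\qquad\text{for all }f\in C_c^\infty(B_1,\mathbb R^d).$$

*Proof.* Put $r_j=2^{-j}$. Let $\mathcal B_j$ consist of the balls of radius $r_j$ centred on a maximal $r_j/2$-separated subset of $B_{10-8r_j}$. On $B_{10-8r_j}$ there is a $C/r_j$-Lipschitz partition of unity subordinate to $\mathcal B_j$. All these balls have $m(B)\le CE$, and Lemma 2 applies with $O=B_{110}$.

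**Non-integer $p$.** Wolff's inequality [HW] states that
$$\int|f|\,d\mu\le C\|\nabla f\|_p\Big(\int_{B_1}\int_0^1\big(r^{-k}\mu(B_r(x))\big)^{p'-1}\frac{dr}r\,d\mu(x)\Big)^{1/p'}.$$
The double integral is at most $C\sum_Bm(B)^{p'-1}\mu(B)$. Lemma 3 gives $\mu(B)\le CP_1(B)$ for every ball. By Lemma 2, the sum is at most $CE^{p'}$. This proves the claim with $\gamma=p'-1$.

**Integer $p$.** For a ball $B$ of radius $r$, set
$$F(B)=\sup\Big\{\Big|\int h\cdot f\Big|:\ f=0\text{ outside }B,\ \operatorname{Lip}f\le1/r\Big\},\qquad\mathcal F(B)=r^k\big(r^{-k}F(B)\big)^{p'}.$$
By (1), $\mathcal F(B)\le Cm(B)^{2\sigma}\mu(B)$. In particular, balls with $\mu(B)=0$ can be ignored.

Let $2\gamma=\min(\sigma,\gamma_0)$, and let $s=2^{-J}\le1/4$ be a constant to be chosen. We claim that, for sufficiently small $\varepsilon_1$ and every $B\in\mathcal B_j$,
$$\mathcal F(B)\le Cm(B)^{2\gamma}P_{m(B)}(B)+Cs^{p'}\sum_{\substack{B'\in\mathcal B_{j+J}\\B'\cap4B\ne\emptyset}}\mathcal F(B'), \tag{22}$$
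with $C$ independent of $s$.

If $P_{m(B)}(B)\ge m(B)^\sigma\mu(B)$, this follows from the preceding bound. Otherwise rescale $B$ to radius $1$ and apply Proposition 4. We have $\theta\le s$ when $\varepsilon_1$ is small. Split a competitor for $F(B)$ as $f=f^{(1)}+f^{(2)}+f^{(3)}$, where
$$f^{(1)}=f(y,0)\chi(|z|/\theta),\qquad f^{(2)}=\big(f(y,z)-f(y,0)\big)\chi(|z|/s).$$

Estimate (12) controls $f^{(1)}$. The function $f^{(3)}$ is bounded, is supported in $4B$, and vanishes for $|z|\le\theta$. So (11) gives
$$\Big|\int h\cdot f^{(3)}\Big|^{p'}\le CP^{p'}\le Cm^{2\sigma}P.$$

Finally, $|f^{(2)}|\le2s$ and $\operatorname{Lip}f^{(2)}\le C$. Its support lies in $4B$ and meets at most $Cs^{-k}$ balls of $\mathcal B_{j+J}$. Before rescaling, $4B\subset B_{10-8r_{j+J}}$, so the partition of unity applies. Summing over these balls and using Hölder's inequality,
$$\Big|\int h\cdot f^{(2)}\Big|\le Cs\sum F(B')=Cs\sum s^{k/p}\mathcal F(B')^{1/p'}\le Cs\Big(\sum\mathcal F(B')\Big)^{1/p'}.$$
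This proves (22).

Let $x_j=\sum_{B\in\mathcal B_j}\mathcal F(B)$ and $y_j=\sum_{B\in\mathcal B_j}m(B)^{2\gamma}P_{m(B)}(B)$. Group the balls according to $2^{-i}\le m(B)<2^{1-i}$. Lemma 2 with $\rho=2^{-i}$ gives
$$\sum_jy_j\le C\sum_{i\ge1}i\,2^{-i\gamma}E^{1+\gamma}\le CE^{1+\gamma}.$$
Each $B'$ occurs in (22) for a bounded number of balls $B$. We can therefore fix $s$ so that $x_j\le Cy_j+\frac12x_{j+J}$. Since $\sup_jx_j\le CE^{p'}$, iteration gives
$$\sum_B\mathcal F(B)\le CE^{1+\gamma}.$$

Now let $f\in C_c^\infty(B_1,\mathbb R^d)$. Write $f=\sum_{j\geq0}f_j$, with $f_0=\varphi_1*f$ and $f_j=(\varphi_{r_j}-\varphi_{r_{j-1}})*f$. For each $l\ge0$,
$$\sum_jr_j^{(l-1)p}\|\nabla^lf_j\|_p^p\le C_l\|\nabla f\|_p^p.$$
Indeed, for $j\ge1$, the function $r_j^{l-1}\nabla^lf_j$ is the convolution of $\nabla f$ with a dilate of a fixed smooth, compactly supported kernel of mean zero. The estimate follows by interpolating between Plancherel's theorem and the $L^\infty$ bound. Poincaré's inequality handles $j=0$.

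For $B\in\mathcal B_j$, put $c_B=\sup_B(|f_j|+r_j|\nabla f_j|)$. Sobolev embedding on each ball gives $\sum_j\sum_{B\in\mathcal B_j}r_j^kc_B^p\le C\|\nabla f\|_p^p$. The partitions of unity and Hölder's inequality now yield
$$\Big|\int h\cdot f\Big|\le C\sum_Bc_BF(B)\le C\Big(\sum_B\mathcal F(B)\Big)^{1/p'}\|\nabla f\|_p.$$
This completes the proof. ∎

## 6. Proofs of Theorems B and A

Put $\mathcal V(\xi)=|\xi|^{(p-2)/2}\xi$ and
$$\mathcal E_v(r)=\min_c\int_{B_r}|\mathcal V(\nabla v)-c|^2.$$
We use the classical estimates for the unconstrained $p$-Laplace system; see [DSV] for a treatment covering all $p>1$. There is $\alpha_0>0$ such that every solution $v$ in $B_r$ satisfies
$$\sup_{B_{r/2}}|\nabla v|^p\le Cr^{-n}\int_{B_r}|\nabla v|^p,\qquad\mathcal E_v(tr)\le Ct^{n+\alpha_0}\mathcal E_v(r)\quad(0<t\le1). \tag{23}$$

*Proof of Theorem B.* In the setting of Proposition 5, let $v$ solve the $p$-Laplace system in $B_1$ with boundary values $u$. Then $\int_{B_1}|\nabla v|^p\le E$. By density, the proposition bounds $\int|\nabla u|^{p-2}\nabla u:\nabla f$ for all $f\in W_0^{1,p}(B_1)$. Taking $f=u-v$ and using monotonicity of the $p$-Laplacian gives
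$$\int_{B_1}|\mathcal V(\nabla u)-\mathcal V(\nabla v)|^2\le CE^{1+\gamma_1},\qquad\gamma_1=\gamma/p'.$$

Rescale this estimate and combine it with (23). On any ball $B_r$ for which $e(r):=r^{-k}\mu(B_r)$ is sufficiently small, we obtain, for $0<t\le1$,
$$e(tr)\le C\big(t^p+t^{-k}e(r)^{\gamma_1}\big)e(r),$$
$$\mathcal E_u(tr)\le Ct^{n+\alpha_0}\mathcal E_u(r)+Cr^ke(r)^{1+\gamma_1}.$$

Under the hypothesis of Theorem B, iterate the first inequality with a fixed small $t$. For small $\varepsilon_0$, this shows that $e(r)\to0$ at a uniform rate for centres in $B_{3/4}$. Iterating again gives $e(r)\le C_\eta r^{p-\eta}$ for every $\eta>0$.

Choose $\eta$ so that $(p-\eta)(1+\gamma_1)>p$. The second inequality then gives $\mathcal E_u(r)\le Cr^{n+\alpha_1}$ for some $\alpha_1>0$. By Campanato's theorem, $\mathcal V(\nabla u)$ is bounded and Hölder continuous on $B_{1/2}$, with uniform bounds. The same holds for $\nabla u$, because $\mathcal V^{-1}$ is locally Hölder continuous. ∎

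*Proof of Theorem A.* Let $\Sigma$ be the complement of the largest open set on which $u$ is locally $C^{1,\alpha}$. By Theorem B, each $x\in\Sigma$ satisfies $r^{-k}\mu(B_r(x))>\varepsilon_0$ for all small $r$. Since $\mu$ has an $L^1$ density, the standard covering argument gives $\mathcal H^k(\Sigma)=0$. For $k=0$, absolute continuity gives $\Sigma=\emptyset$.

Now suppose that $p$ is not an integer. We follow the argument used for homogeneous targets in [NVV]. Given stationary maps $u_i$ with bounded energy, pass to a subsequence whose energy measures converge weakly to $\mu_\infty$. The usual monotonicity of $r^{-k}\mu(B_r(x))$ passes to the limit. Thus $\mu_\infty$ has a finite, upper semicontinuous $k$-density at every point.

Let $\Sigma_\infty$ be the closed set where this density is at least $\varepsilon_0$. Marstrand's theorem [M, Theorem 14.10] says that a positive, finite $k$-density can exist on a set of positive measure only if $k$ is an integer. Hence $\mu_\infty(\Sigma_\infty)=0$. Off $\Sigma_\infty$, Theorem B gives subsequential $C^1_{\rm loc}$ convergence. Together these facts give strong convergence in $W^{1,p}_{\rm loc}$.

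Strong compactness, monotonicity and Theorem B allow Federer's dimension reduction, as in [HL]. If $\Sigma\ne\emptyset$, it produces a nonconstant $0$-homogeneous map of locally finite energy that is invariant along a subspace of dimension $j\ge\dim\Sigma$. Finite energy forces $n-j>p$. Therefore $\dim\Sigma\le n-\lfloor p\rfloor-1$. ∎
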